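# Dade's Conjecture in the Defining Characteristic and Generalized Gelfand–Graev Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dade's conjecture predicts that the number of irreducible characters of given defect in a $p$-block is determined $p$-locally. We prove it in the defining characteristic, with Uno's congruence refinement, for the symplectic and orthogonal groups over every finite field. In particular it holds for all finite simple groups of types $B_n$, $C_n$, $D_n$ and ${}^2D_n$. The main tool is a cancellation theorem for arbitrary reductive groups in arbitrary characteristic. It reduces the alternating sum over parabolic subgroups to the data from which generalized Gelfand–Graev representations are induced. For classical groups in characteristic $2$, only the special data singled out by Geck and by Dong and Yang contribute.

## 0. Introduction

**0.1.** Fix a power $q$ of a prime $p$ and an algebraic closure $\mathbf k$ of $\mathbb F_q$. Let $\mathbf G$ be a reductive group over $\mathbb F_q$, not necessarily connected, with Lie algebra $\mathfrak g$ and positive roots $\Phi^+$. Bold letters denote algebraic groups, and the corresponding light letters denote their groups of rational points.

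A real cocharacter $x$ gives a grading $\mathfrak g=\bigoplus_i\mathfrak g_x(i)$ and a parabolic subgroup $\mathbf P_x=\mathbf L_x\mathbf U_x$, where $\mathbf L_x$ is the centralizer of $x$. Let $\mathbf U_{x,2}$ and $\mathbf U_{x,2+}$ be generated by the root subgroups of weight $\ge2$ and $>2$, respectively. Their quotient is $\mathbf L_x$-equivariantly isomorphic to $\mathfrak g_x(2)$. Put $\mathfrak m_x=\mathfrak g_x(2)^*\subseteq\mathfrak g^*$, and fix a nontrivial character $\psi$ of $\mathbb F_q$. If $x$ and $\lambda\in\mathfrak m_x$ are defined over $\mathbb F_q$, then $\psi\circ\lambda$ defines a linear character $\chi_\lambda$ of $U_{x,2}$.

**0.2.** When $x=d$ is a weighted Dynkin diagram, $\lambda$ is general and $p$ is good, induction of $\chi_\lambda$ gives a multiple of Kawanaka's generalized Gelfand–Graev representation [K]. Geck [G] extended the construction to bad $p$, provided that the form $\sigma_\lambda(a,b)=\lambda([a,b])$ on $\mathfrak g_d(1)$ is nondegenerate. For classical groups with $p=2$, Dong and Yang [DY] proved his conjecture that this can be achieved exactly when $d$ is special.

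We show that the pairs $(d,\lambda)$ also control the number of characters of the parabolic subgroups, and we apply this to the following conjecture. For an irreducible character $\chi$ of a finite group $H$, put $\operatorname{cod}\chi=|H|/\chi(1)$.

**Conjecture 0.3** (Dade [D], Uno [U]). *Let $H$ be a finite group with $O_p(H)=1$, and let $B$ be a $p$-block of positive defect. For a chain $\sigma=(1<Q_1<\dots<Q_n)$ of $p$-subgroups, let $k(\sigma,B,e,r)$ count the irreducible characters $\chi$ of $N_H(\sigma)$ whose block induces to $B$ and for which $\operatorname{cod}\chi=p^ea$ with $a\equiv\pm r\pmod p$. Then, for all $e\ge 0$ and all $r$ prime to $p$,*
$$\sum_{\sigma/H}(-1)^n\,k(\sigma,B,e,r)=0 .$$

Dade's ordinary conjecture is the statement without $r$.

**0.4.** In the defining characteristic, Dade's conjecture was proved for $GL_n(q)$ by Olsson and Uno [OU], for $SL_n(q)$ by Sukizaki [Su], and for unitary groups by Ku [Ku]. Some other groups of small rank have been treated by explicit character calculations; see for example [AHH]. In general type one knows the sum over all $e$ [KR] and the count of characters of degree prime to $p$ [Sp]. To our knowledge, no family of unbounded rank outside type $A$ has been settled. The obstacle is that the characters of the parabolic subgroups are unknown.

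**Theorem 0.5.** *Conjecture 0.3 holds at the defining prime, for every $q$, for the groups $Sp_{2n}(q)$, $SO^{\pm}_m(q)$ and $\Omega^{\pm}_m(q)$ with $m\ge5$, and for their central quotients.*

Here $m$ may be odd, and $SO$ always means the connected orthogonal group.

**0.6.** The proof never lists the characters of a parabolic subgroup. We write Dade's sum as an Euler integral over the building and cancel along rays issuing from optimal cocharacters. One term remains for each class of pairs $(d,\lambda)$ with $\lambda$ in a canonical orbit (Theorem 2.1). For classical groups this term is Dade's sum for the stabilizer of $\lambda$ when $\sigma_\lambda$ is nondegenerate, and it vanishes otherwise. The resulting recursion is solved using Lusztig's symbols.

Sorting characters by depth is an idea of Moy and Prasad [MP]. Moving a cocharacter along a line is familiar from degenerate Whittaker models [GGS]. The termwise addition of symbols used in Sections 4 and 5 is Lusztig's description of truncated induction [L3].

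**0.7.** Section 1 contains preliminaries and reduces Theorem 0.5 to an explicit evaluation. Section 2 proves the cancellation theorem, and Section 3 computes its terms for classical groups. Section 4 counts characters of Levi subgroups. Section 5 completes the proof, and Section 6 records what remains open.

*Notation.* (1) For a finitely supported sequence $\gamma=(\gamma_1,\gamma_2,\dots)$, put $|\gamma|=\sum\gamma_i$, $n(\gamma)=\sum(i-1)\gamma_i$ and $\mathbf x^\gamma=\prod x_i^{\gamma_i}$. Put $Y_k=x_1\cdots x_k$.

(2) For $q$ odd, $\eta$ is the quadratic character and $\kappa=\eta(-1)$. For $q$ even, $\kappa=1$.

(3) "Rational" means defined over $\mathbb F_q$.

## 1. Preliminaries

### 1.1. Counting characters

Let $\mathcal R$ be the group algebra over $\mathbb Q$ of $\mathbb Q_p^\times/\pm(1+p\mathbb Z_p)$. Write $[a]$ for the class of $a$, and let $\mathcal R_0$ be the span of the classes of units. We adjoin an element $c$ with $c^2=4[2]$.

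Fix $z\in G$, central in $\mathbf G$, with $z^2=1$. Fix also a group $\Xi$ of homomorphisms $G\to\{\pm1\}$ which are trivial on every $U_x$. For $z\in H\le G$, the *type* of $\chi\in\operatorname{Irr}H$ consists of:

- the sign $\omega(\chi)=\chi(z)/\chi(1)$;
- the stabilizer $\Xi_\chi$ of $\chi$ under tensoring;
- for $\xi,\xi'\in\Xi_\chi$, the commutator $\pm1$ of the intertwiners $\chi\cong\chi\xi$ and $\chi\cong\chi\xi'$.

A *weight* $w$ is a function of the type. Put
$$D^w(H)=\sum_{\chi\in\operatorname{Irr}H}w(\chi)\,[\operatorname{cod}\chi].$$
We omit $w$ when it is fixed. For $Z\subseteq\mathfrak m_x$, the sum $D(H\mid Z)$ is restricted to characters lying over some $\chi_\lambda$ with $\lambda\in Z$ rational. The Clifford correspondence over a normal subgroup on which $\Xi$ is trivial preserves $\operatorname{cod}$ and types.

### 1.2. Euler integrals

We integrate constructible functions on semialgebraic sets by giving an open $i$-cell the measure $(-1)^i$. We use Fubini's theorem and two standard facts.

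(E1) A right continuous step function $\varphi$ on $(0,\infty)$ has integral $-\varphi(0+)$, the same as the constant $\varphi(0+)$.

(E2) Let a finite group $H$ act on a compact polyhedron $\Sigma$, and let $\varphi$ be a conjugation invariant function on subgroups. Then $\int_{\Sigma/H}\varphi(H_\sigma)$ depends only on the equivariant homotopy type of $\Sigma$.

Let $\mathfrak a$ be the space of real cocharacters of a maximal split torus. Let $W$ be the group induced on $\mathfrak a$ by the normalizer of this torus in $G$. The vector building $\mathcal B(G)$ is the set of rational real cocharacters $x$ modulo conjugation by $U_x$. The stabilizer of $x$ is $P_x$, and $\mathcal B(G)/G=\mathfrak a/W$. Define
$$A(G)=\int_{\mathfrak a/W}D(P_x),\qquad E(G)=\int_{\mathfrak a/W}[\,|U_x|\,]\,D(L_x).$$
Thus $E(G)$ is the part of $A(G)$ coming from characters trivial on $U_x$.

### 1.3. Weighted Dynkin diagrams

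Fix a norm on cocharacters invariant under $\mathbf G$ and the Galois group. Call $y$ *adapted* to $0\ne\lambda\in\mathfrak g^*$ if $\lambda$ vanishes on $\mathfrak g_y(i)$ for all $i<2$. Call $y$ *optimal* if it is adapted and of least norm. Let $X_y$ be the set of $\lambda\in\mathfrak m_y$ for which $y$ is optimal. We need the following results of Kempf [Ke], Hesselink, Kirwan and Ness, and Clarke and Premet; see [CP, §§2, 7].

(I1) If $\lambda$ has an adapted cocharacter, it has an optimal one $y$, which may be taken rational if $\lambda$ is. The group $\mathbf U_{-y}$ permutes the optimal cocharacters simply transitively. An adapted $y$ is optimal if and only if the component of $\lambda$ in $\mathfrak m_y$ lies in $X_y$.

(I2) $X_y$ is the union of the nonvanishing loci of the $\mathbf L_y^\circ$-semi-invariant polynomials whose weight is a nonzero multiple of $(y,\cdot)$. It is nonempty exactly when $y$ is conjugate to a nonzero weighted Dynkin diagram.

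By (I1), elements of $X_d$ which are $\mathbf G$-conjugate are $\mathbf L_d$-conjugate. There are finitely many nilpotent coadjoint orbits [X], so $\mathbf L_d^\circ$ has a dense orbit in $\mathfrak m_d$. Hence any single nonzero polynomial as in (I2) defines $X_d$. It follows that $X_d$ is affine and contains a unique closed orbit $X_d^{\rm cl}$.

For $\lambda\in X_d^{\rm cl}$, the reduced stabilizer $\mathbf C_\lambda$ of $\lambda$ in $\mathbf L_d$ is reductive [R]. We put $X_0^{\rm cl}=\{0\}$.

### 1.4. Reduction of the main theorem

Let $G=Sp(V)$ or $O(V)$, with $\dim V$ even if $q$ is even. Take $z=-1$. For $Sp(V)$ take $\Xi=1$.

For $O(V)$ with $q$ odd, let $\Xi$ be generated by $\det$ and the spinor norm $\operatorname{sn}$. The latter sends the reflection in $v$ to $\eta(\langle v,v\rangle)$. Let $\delta(V)=\operatorname{sn}(-1)$ be the quadratic character of the Gram determinant. For $q$ even, $\Xi$ is generated by $\det:=(-1)^{\rm Dickson}$, and $\delta(V)=\pm1$ is the type of $V$.

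Let $\iota(\chi)$ and $\varsigma(\chi)$ be $1$ or $0$ according as $\chi$ is or is not fixed by $\det$ and by $\operatorname{sn}$, respectively. Let $\tau(\chi)$ be the commutator of the two intertwiners if $\chi$ is fixed by both, and $0$ otherwise. The weights $\omega,\varsigma,\tau$ are used only for odd $q$. All these weights are multiplicative on direct products, and hence so is $A^w$.

For $m\ge1$, sum over the isometry classes of $V$ of dimension $m$ and put
$$o_m^w=\sum_VA^w(O(V)),\qquad o_m^{\delta w}=\sum_V\delta(V)A^w(O(V)).$$
We call the following weights *thin*:
$$\delta,\ \iota,\ \delta\iota,\ \omega\iota,\ \omega\varsigma,\ \iota\varsigma,\ \omega\iota\varsigma,\ \tau,\ \omega\tau .$$
Finally, put $r_1(a,b)=ab$ and $r_2(a,b)=a^2+b^2-1$. For $m\ge3$, put $r_m(a,b)=2ab$ if $m$ is odd and $r_m(a,b)=a^2+b^2$ if $m$ is even.

**Theorem 1.5.**

1. *$A^w(Sp(V))=1$ for $w=1,\omega$.*
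2. *If $q$ is odd, then $o^1_m=r_m(c,c)$ and $o_m^\omega=r_m(c,0)$. Moreover $o_1^\varsigma=2[2]$, $o_2^\varsigma=1$, and $o_m^\varsigma=0$ for $m\ge3$.*
3. *If $q$ and $m$ are even, then $o_m^1=c^2$.*
4. *If $w$ is thin, then $o_m^w=0$ for $m\ne2$, and $o_2^w$ is the integer $\epsilon_w$ of Lemma 4.3.*

*Deduction of Theorem 0.5.* Let $G_1$ be $Sp(V)$, $SO(V)$ or $\Omega(V)$. For even $q$ we have $SO_{2n+1}(q)\cong Sp_{2n}(q)$, so the parity restriction on $V$ is harmless.

The complex of $p$-subgroups of $G_1$ is equivariantly homotopy equivalent to its spherical building [TW]. By (E2), $\sum_{\sigma/G_1}(-1)^nD^w(N_{G_1}(\sigma))$ therefore equals
$$A^w(G_1):=\int_{\mathfrak a/W}|G:G_1P_x|\,D^w(P_x\cap G_1).$$
The blocks of $G_1$ of positive defect are distinguished by their central characters [H]. Block induction from the normalizer of a nontrivial chain preserves the central character and gives a block of positive defect. So it suffices to show that $A^w(G_1)\in\mathcal R_0$ for $w=1$, and also for $w=\omega$ if $-1\in G_1$. This covers the central quotients as well.

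For $Sp(V)$ this is (1). Otherwise $G_1$ is the common kernel of a subgroup $\Xi_1\le\Xi$, and Clifford theory gives
$$|G:G_1H|\,D^w(H\cap G_1)=\sum_{\chi\in\operatorname{Irr}H}\frac{w(\chi)}{i_\chi}\sum_\pi\Big[\frac{\operatorname{cod}\chi}{i_\chi\,\pi(1)}\Big].\tag{1.5.1}$$
Here $i_\chi$ is the length of the $\Xi_1$-orbit of $\chi$. The inner sum is over the irreducible projective representations of the stabilizer, for the cocycle determined by the type of $\chi$.

Let $q$ be even. By (3) and (4), $A^1(G)=2[2]$ and $A^\iota(G)=0$. Hence $A^1(G_1)=1$.

Let $q$ be odd. For $w=1,\iota$, the values $o_m^w$ and $o_m^{\delta w}$ show that $A^w(G)\in\mathcal R_0$. For the other listed weights, $A^w(G)=0$ when $\delta(V)=-1$, because tensoring with $\operatorname{sn}$ then reverses $\omega$ and fixes no character. So again $A^w(G)\in\mathcal R_0$. Rescaling the form gives the same conclusion with $\operatorname{sn}$ replaced by $\operatorname{sn}\cdot\det$. These weights span all functions of the type, and (1.5.1) finishes the proof. ∎

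## 2. The cancellation theorem

In this section $\mathbf G$, $p$ and $w$ are arbitrary. For a rational Dynkin cocharacter $d$ and a rational $\lambda\in X_d^{\rm cl}$, put
$$A(d,\lambda)=\int_{\nu\in\mathcal B(C_\lambda)/C_\lambda}D\big((C_\lambda\cap P_\nu)U_d\mid\lambda\big).$$
In particular $A(0,0)=A(G)$.

**Theorem 2.1.** *Summing over the $G$-classes of such pairs, we have*
$$E(G)=\sum_{(d,\lambda)}A(d,\lambda).$$

*Proof.* Let $x,\nu\in\mathfrak a$ and $x'=x+\epsilon\nu$, with $\epsilon>0$ small. Then $P_{x'}=(L_x\cap P_\nu)U_x$ and
$$U_{x,2+}\subseteq U_{x',2+}\subseteq U_{x',2}\subseteq U_{x,2}.$$
The two middle groups correspond to the $\nu$-weights $>0$ and $\ge0$ in $\mathfrak g_x(2)$. Hence, for any set $X$,
$$D(P_{x'}\mid \mathfrak m_{x'}\cap X)=D\big(P_{x'}\mid\{\lambda\in\mathfrak m_x:\lim_{t\to0}\nu(t)\lambda\text{ exists and lies in }X\}\big).\tag{2.1.1}$$

*Step 1: depth.* Put $\varphi(x)=D(P_x\mid\mathfrak m_x\setminus0)$. An irreducible character of $P_x$ which is nontrivial on $U_x$ contributes to $\varphi(tx)$ for exactly one $t>0$. A point has measure $1$ and an open ray has measure $-1$. Integrating along rays gives
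$$E(G)=A(G)+\int_{\mathfrak a/W}\varphi .$$

*Step 2: motion away from the optimal cocharacter.* Let $0\ne\lambda\in\mathfrak m_x$ be rational. The torus generated by $x$ scales $\lambda$, so it lies in the optimal parabolic subgroup of $\lambda$. Thus some rational optimal $y$ commutes with $x$, and after conjugation by $L_x$ we have $y\in\mathfrak a$. By simple transitivity in (I1), any two rational optimal cocharacters commuting with $x$ are conjugate under $L_x\cap U_{-y}$.

The rational points of $\mathfrak m_x\setminus0$ therefore form the disjoint union
$$\bigsqcup_{y\in\mathfrak a/W_x}L_x\times^{L_x\cap P_{-y}}Z_{x,y},$$
where $Z_{x,y}$ consists of those points for which $y$ is optimal. Only nonzero Dynkin cocharacters $y$ occur. By (I1), $\lambda\in Z_{x,y}$ exactly when its limit under $x-y$ exists and lies in $X_y$. The Clifford correspondence and (2.1.1) give
$$\varphi(x)=\sum_{y\in\mathfrak a/W_x}\varphi_y(x),\qquad \varphi_y(x)=D(P_{x'}\mid\mathfrak m_{x'}\cap X_y),\qquad x'=x+\epsilon(x-y).$$
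Integrating over the $W$-orbits of pairs $(x,y)$, we obtain
$$\int_{\mathfrak a/W}\varphi=\sum_{y\in\mathfrak a/W}\int_{\mathfrak a/W_y}\varphi_y .$$

The formula for $\varphi_y$ shows that $t\mapsto\varphi_y(y+t\nu)$ is a right continuous step function. By (E1), we may replace it by its value for small $t>0$. Applying (2.1.1) at $y$, this value is
$$D\big((L_y\cap P_\nu)U_y\mid\{\lambda\in X_y:\lim_{t\to0}\nu(t)\lambda\text{ exists in }X_y\}\big).$$
Here we used that $X_y$ is open and stable under $\mathbf L_y$.

Write $L=L_y$. Let $K_\lambda\subseteq\mathcal B(L)$ be the set of $\nu$ for which the limit exists in $X_y$. Another application of the Clifford correspondence gives
$$\int_{\mathfrak a/W_y}\varphi_y=\sum_{\lambda\in X_y(\mathbb F_q)/L}\ \int_{K_\lambda/L_\lambda}D\big((L_\lambda\cap P_\nu)U_y\mid\lambda\big).\tag{2.1.2}$$

*Step 3: closed orbits.* Since $X_y$ is affine, $K_\lambda$ meets every apartment in a closed convex polyhedral cone.

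Suppose that $\lambda\notin X_y^{\rm cl}$. Kempf's theorem [Ke, Theorems 3.4 and 4.2] provides a nonzero point $\nu_0\in K_\lambda$, fixed by $L_\lambda$, which drives $\lambda$ into $X_y^{\rm cl}$. No point of $K_\lambda$ is opposite to $\nu_0$. Otherwise the limits along a representative of $\nu_0$ and along its inverse would both exist, and that representative would fix $\lambda$. So the unit sphere of $K_\lambda$ contracts equivariantly along geodesics. By (E2), the open rays cancel the vertex of the cone, and the term of $\lambda$ in (2.1.2) vanishes.

Suppose that $\lambda\in X_y^{\rm cl}$ and $\nu\in K_\lambda$. The limit $\lambda'$ lies in the orbit of $\lambda$. By [BMRT, Theorem 3.3], it is then conjugate to $\lambda$ under $\mathbf L\cap\mathbf U_\nu$. The stabilizer of $\lambda'$ in this group is contracted by $\nu$, so it is connected. By Lang's theorem the conjugating element can be chosen rational.

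Thus every point of $K_\lambda$ comes from $\mathcal B(C_\lambda)$. The map $\mathcal B(C_\lambda)\to\mathcal B(L)$ is injective, because any two points lie in one apartment. Hence $K_\lambda=\mathcal B(C_\lambda)$, and the term of $\lambda$ is $A(y,\lambda)$. ∎

## 3. The local terms in types $B$, $C$ and $D$

### 3.1. Two flags

Let $G$ be as in 1.4, and write $\langle\,,\rangle$ for the bilinear form on $V$. Let $d$ correspond to the partition $\mu$ of $\dim V$, with multiplicities $m_j$. It grades $V=\bigoplus V_i$, with $\dim V_i=m_{|i|+1}+m_{|i|+3}+\cdots$.

Call $j$ *symplectic* if $j$ is odd and $G=Sp(V)$, or if $j$ is even and $G=O(V)$. Otherwise call $j$ *quadratic*. Let $V'$ be the sum of the $V_i$ with $i+1$ symplectic, and let $V''$ be the sum of the others. When $\dim V$ is even, $\mu$ is special exactly when $\dim V_j$ is even for every symplectic part $j$ of $\mu$; see [DY, §1.2].

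We identify $\mathfrak g$ with the symmetric tensors in $V\otimes V$ for $Sp(V)$, and with $\Lambda^2V$ for $O(V)$. Then $\lambda\in\mathfrak g^*$ is a quadratic form in the first case and an alternating form in the second. Write its bilinear form as $\langle Tv,v'\rangle$. An element $\lambda\in\mathfrak m_d$ amounts to a form on $V_1$ together with maps $T:V_i\to V_{i-2}$ for $i\ge2$.

These maps form two chains, ending in $V_0$ and $V_1$. The chain in $V'$ ends in a space with an alternating form. The chain in $V''$ ends in a space with a quadratic form $Q$. Pull these forms back to each $V_i$, and let $\Delta_i$ be the discriminant, halved for quadratic forms of odd dimension. The polynomial $\prod_{i\ge1}\Delta_i^{\,i}$ is a nonzero semi-invariant as in (I2).

So $\lambda\in X_d$ exactly when the two chains are flags of nondegenerate subspaces. The stabilizer of $\lambda$ is the product $C'\times C''$ of their isometry groups. Here $C'=\prod_{j\text{ symplectic}}Sp(M_j)$, where the $M_j$, of dimension $m_j$, are the successive orthogonal complements in the first flag.

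### 3.2. The closed orbit

Let $q$ be odd. Then $X_d$ is a single orbit, and $C''=\prod_{j\text{ quadratic}}O(M_j)$. The classes of triples $(V,d,\lambda)$ with given $\mu$ correspond to independent choices of the isometry classes of these $M_j$. For $G=O(V)$ we rescale the form on $M_j$ by $(-1)^{(j-1)/2}$. Then $\det$, $\operatorname{sn}$ and $\delta$ for $V$ are the products of those for the $M_j$.

Let $q$ be even. The members of even dimension split the quadratic flag into an orthogonal sum of *segments*. In each segment the last member has even dimension and all other nonzero members have odd dimension. For $G=Sp(V)$ there may also be a *tail*, all of whose members have odd dimension. Let $\operatorname{seg}(\mu)$ be the number of segments.

Consider the closed condition that, within each segment and within the tail, all members of odd dimension have the same radical. If $M$ is a nondegenerate quadratic space of even dimension and $e\in M$ is nonsingular, then
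$$O(M)_e=\mathbb Z/2\times Sp(e^\perp/e),\tag{3.2.1}$$
where $\mathbb Z/2$ is generated by the reflection in $e$. If $M$ has odd dimension and radical spanned by $e$, then $O(M)=Sp(M/e)$. By Witt's theorem our condition defines a single orbit, which must be $X_d^{\rm cl}$.

The rational forms of this orbit are given by a sign $\delta$ for each segment. For $G=O(V)$ their product is $\delta(V)$. The group $C''$ is the product of:

- $O_m^\pm(q)$ for each segment with just one member, of dimension $m$;
- $\mathbb Z/2$ times symplectic groups for each longer segment;
- symplectic groups for the tail.

These identifications come from bijective homomorphisms of algebraic groups, so they respect buildings.

Let $\Theta$ be the set of irreducible characters of $U_d$ lying over $\chi_\lambda$. Call a symplectic part $j$ of $\mu$ *bad* if $q$ is even and $\dim V_j$ is odd. By [DY], bad parts force $\sigma_\lambda$ to be degenerate. We need the following more precise information.

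**Lemma 3.3.** *The $C_\lambda$-set $\Theta$ is the product, over the bad parts $j$, of the sets of quadratic forms on $M_j$ polarizing to its symplectic form. All $\theta\in\Theta$ have the same degree. Each extends to its stabilizer in $C_\lambda U_d$, with $z$ acting trivially.*

*Proof.* The space $\mathfrak g_d(1)$ is the degree $1$ part of $V'\otimes V''$, and
$$\sigma_\lambda(a,b)=\pm\langle(T\otimes1+1\otimes T)a,b\rangle .$$
We have $V'=\bigoplus M_j\otimes J_j$, where $J_j$ is a Jordan block of size $j$. Hence $\mathfrak g_d(1)$ is the orthogonal sum of the spaces $M_j\otimes N_j$, where $N_j=V_j\oplus V_{j-2}\oplus\dots\oplus V_{2-j}$. On such a space the form is $\langle\,,\rangle\otimes\beta$, with $\beta$ symmetric and
$$\beta(n,n')=\sum_i\pm\langle Tn_i\pm n_{i-2},\,n'_{2-i}\rangle,\qquad n_{-j}=0.\tag{3.3.1}$$
So the radical of $\beta$ is isomorphic to the kernel of $T^j:V_j\to V_{-j}$, which is the radical of the polar form of $Q$ on $V_j$. It is a line if $j$ is bad and is zero otherwise.

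Push out $\mathbf U_d/\mathbf U_{d,2+}$ along $\lambda$. This gives a central extension of $\mathfrak g_d(1)$ by $\mathbb G_a$ with commutator $\sigma_\lambda$. It is the central product of the preimages $\mathbf H_j$ of the $M_j\otimes N_j$. It suffices to treat one factor, so we drop the index $j$.

*Canonical lifts.* For $0\ne v\in M$, choose a cocharacter of $Sp(M)$ with weights in $\{1,0,-1\}$ whose weight $1$ space is spanned by $v$. The elements of $\mathbf H$ which it contracts to $1$ form a subgroup mapping isomorphically onto $v\otimes N$. This subgroup is independent of the choice, since any two choices are conjugate under their common parabolic subgroup.

Let $u(v,n)$ be the resulting lift of $v\otimes n$. It is additive in $n$ and equivariant under $\mathbf C_\lambda$, and $u(av,n)=u(v,an)$. We claim that
$$u(v,n)\,u(v',n)\,u(v+v',n)^{-1}=\langle v,v'\rangle\,Q_N(n)\in\mathbb G_a\tag{3.3.2}$$
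for a $C''$-invariant quadratic form $Q_N$ with polar form $\pm\beta$.

If $\langle v,v'\rangle=0$, the three lifts lie in the subgroup contracted by a cocharacter whose positive space is a Lagrangian containing $v$ and $v'$. The left side is then trivial. If $\langle v,v'\rangle=1$, the left side is independent of the pair, by transitivity of $Sp(M)$. It is homogeneous of degree $2$ in $n$, by the action of $d$. This defines $Q_N$. Scaling gives the general case, and expanding at $n+n'$ gives the polar form.

*The case where $j$ is not bad.* There is a unique irreducible character $\theta$ of $H$ over $\psi$. A Sylow $p$-subgroup of $C_\lambda$ stabilizes a Lagrangian $M^+\subseteq M$. The elements $u(v,n)$ with $v\in M^+$ generate a stable lift of the Lagrangian $M^+\otimes N$. So $\theta$ is induced from a linear character invariant under this Sylow subgroup.

*The case where $j$ is bad.* Let $e$ span the radical of $\beta$. We show that $Q_N(e)\ne0$. Lift the data to the Witt vectors of $\mathbb F_q$, keeping the decomposition of $V'$. The construction of $Q_N$ lifts, and $2Q_N(n)=\pm\beta(n,n)$.

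The form (3.3.1) has exactly one diagonal block. It lies on $V_1$ or $V_0$ and is, up to sign, the polar form of $Q$. So $Q_N(n)$ is $\pm Q(n_1)$ or $\pm Q(n_0)$, plus terms $\pm\langle Tn_i,n_{2-i}\rangle$ and $\pm\langle n_i,n_{-i}\rangle$. Modulo $2$ and at $n=e$, each of the latter terms equals $\langle T^je_j,e_j\rangle=0$. Thus $Q_N(e)=Q(e_j)$, which is nonzero because $Q$ is nondegenerate on $V_j$. We normalize $Q_N(e)=1$; then $C''$ fixes $e$.

The irreducible characters $\theta$ of $H$ over $\psi$ have a common degree. They correspond to the extensions of $\psi$ to the preimage $R$ of $M\otimes e$. By (3.3.2), these extensions are
$$u(v,e)\mapsto\psi(Q_M(v)),$$
where $Q_M$ runs through the $|M|$ quadratic forms polarizing to $\langle\,,\rangle$.

The space $(N,Q_N)$ is nondegenerate of odd dimension. So a Sylow $2$-subgroup $S$ of $C''$ stabilizes a totally singular subspace $N^+$ of dimension $(\dim N-1)/2$. By (3.3.2), the $u(v,n)$ with $n\in N^+$ generate a lift of $M\otimes N^+$. Then $\theta$ is induced from the linear character which is trivial on this lift and is the given character on $R$. That linear character is invariant under $O(Q_M)\times S$, and the other factors of $C'$ act trivially on $H$.

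*Extension.* In both cases, let $I$ be the stabilizer of $\theta$ in $C_\lambda/\langle z\rangle$. We have shown that $\theta$ extends to the semidirect product of $H$ with a Sylow $p$-subgroup of $I$. It extends over the other Sylow subgroups by coprimeness. Hence it extends to $I\ltimes H$ [I, (6.28), (11.31)]. ∎

Put $b(\mu)=\frac12(\dim\mathfrak g_d(0)+\dim\mathfrak g_d(1)-\operatorname{rank}\mathbf G)$.

**Proposition 3.4.**

1. *If $q$ is odd or $\mu$ is special, then $A^w(d,\lambda)=[q]^{|\Phi^+|-b(\mu)}A^w(C_\lambda)$.*
2. *Otherwise $A^w(d,\lambda)$ is a multiple of $o_m^1-c^2A^1(Sp_{m-2}(q))$ for some even $m$ with $2\le m<\dim V$.*

*Proof.* By Lemma 3.3 and the theorems of Clifford and Gallagher, for $z\in P\le C_\lambda$ we have
$$D^w(PU_d\mid\lambda)=\big[\,|U_d|/\theta(1)\,\big]\sum_{\theta\in\Theta/P}D^w(P_\theta).$$
In case (1), $\Theta$ is a point and $\theta(1)=q^{\dim\mathfrak g_d(1)/2}$. This gives the formula.

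In case (2), take a bad part $j$ and put $M=M_j$, $m=m_j$. The integral factorizes over the direct factors of $C_\lambda$, and $\Xi$ is trivial on $Sp(M)$. The factor belonging to $Sp(M)$ is
$$\sum_{Q_M}\ \sum_{\mathcal F/O(Q_M)}(-1)^{|\mathcal F|}D^1\big(O(Q_M)_{\mathcal F}\big).$$
Here $Q_M$ runs through one form of each type, and $\mathcal F$ through the flags of nonzero isotropic subspaces, including the empty flag.

Remove the nonsingular lines from the poset of nonzero isotropic subspaces. Passing to the subspace of singular vectors is an equivariant deformation retraction of what remains onto the poset of totally singular subspaces. By (E2), the flags without a nonsingular line contribute $o_m^1$.

The other flags begin with a nonsingular line, and these lines form one orbit. By (3.2.1), they contribute $-2[2]\,A^1(Sp_{m-2}(q))$ for each of the two forms. ∎

## 4. Characters of Levi subgroups

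### 4.1. Symbols

Put $g^0=(1,0,1,0,\dots)$ in type $B$ and $g^0=(0,1,0,1,\dots)$ in type $D$. The *gaps* of a finitely supported integer sequence $\alpha$ are $g_i=\alpha_i-\alpha_{i+1}+g_i^0$. Call $\alpha$ *admissible* if all gaps are nonnegative and no two consecutive gaps vanish.

A position $i$ is *single* if $g_{i-1}$ and $g_i$ are positive, where $g_0=\infty$. Let $f(\alpha)$ be the number of single positions. Summing over admissible sequences, put
$$S_B(a),\ S_D(a)=\sum_\alpha a^{f(\alpha)}\mathbf x^\alpha .$$
In particular $S_D(0)=\prod_j(1-Y_{2j})^{-1}$.

List the entries of a Lusztig symbol in decreasing order, and subtract the corresponding list for the symbol of rank zero. The result is an admissible sequence $\alpha$. The rank is $|\alpha|$, and the single positions correspond to the unrepeated entries. The classification of unipotent characters [L1], [C, §13.8] reads as follows.

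- A sequence of type $B$ carries $2^{f-1}$ unipotent characters of $Sp_{2n}(q)$, and as many of $SO_{2n+1}(q)$.
- A sequence of type $D$ carries $2^f$ unipotent characters of $O^+_{2n}(q)$ and $O^-_{2n}(q)$ together. If $f>0$, half belong to each group, and none is fixed by $\det$. If $f=0$, the one character is fixed by $\det$, and $\delta=1$.

In each case $[\operatorname{cod}\rho]=[q]^{|\Phi^+|-n(\alpha)}[2]^{\lfloor f/2\rfloor}$.

### 4.2. Jordan decomposition

We use [L1], [L2] and, for the full orthogonal groups, [AMR, §1]. An irreducible character $\chi$ of $Sp_{2n}(q)$, $SO_{2n+1}(q)$ or $O_{2n}^\pm(q)$ is given by a semisimple class $(s)$ of the dual group and a unipotent character of its centralizer.

Write $u=\zeta+\zeta^{-1}$ for an eigenvalue $\zeta$ of $s$, and $V_\pm$ for its $\pm1$-eigenspaces. The parameters of $\chi$ are then:

- a finitely supported, Frobenius invariant function $u\mapsto\pi_u$ from $\mathbf k\setminus\{\pm2\}$ to partitions;
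- unipotent characters $\rho_+,\rho_-$, with sequences $\alpha_+,\alpha_-$ of types $(B,D)$, $(B,B)$ or $(D,D)$, respectively.

For even $q$, the data with index $-$ are absent. With $\gamma=\alpha_++\alpha_-+\sum_u\pi_u$, we have $|\gamma|=n$ and
$$[\operatorname{cod}\chi]=[q]^{|\Phi^+|-n(\gamma)}[2]^{\lfloor f(\alpha_+)/2\rfloor+\lfloor f(\alpha_-)/2\rfloor}.$$
The characters of general linear groups are described in the same way, by functions $\zeta\mapsto\pi_\zeta$ on $\mathbf k^\times$.

For $O_{2n}^\pm(q)$, comparison with the decomposition for $SO^\pm_{2n}(q)$ gives $\iota(\chi)=\iota(\rho_+)\iota(\rho_-)$. The sign $\delta$ is multiplicative over the decomposition of the space under $s$. For $Sp_{2n}(q)$ and $O^\pm_{2n}(q)$ with $q$ odd, evaluating at $-1$ the torus character dual to $s$ gives
$$\omega(\chi)=\delta(V_-)\,\eta\Big(\prod_u(2+u)^{|\pi_u|}\Big).$$

We also need the characters fixed by $\operatorname{sn}$. Let $\chi_0\in\operatorname{Irr}SO(V)$ belong to $(s,\rho)$, with $\rho$ a unipotent character of the connected centralizer. Then $\chi_0\operatorname{sn}$ belongs to $(-s,\rho)$. By [L2, Proposition 5.1], the characters belonging to such a pair form one orbit under diagonal automorphisms. Its length is the order of the stabilizer of $\rho$ in the rational component group of the centralizer. On passing to $Spin(V)$, this order doubles exactly when $(s,\rho)$ and $(-s,\rho)$ are conjugate. So this is the condition for $\chi_0$ to split on $\Omega(V)$, that is, for $\chi_0\operatorname{sn}=\chi_0$.

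It follows that the characters fixed by $\operatorname{sn}$ are counted by the parameters with
$$\pi_u=\pi_{-u},\qquad\rho_+=\rho_- .\tag{4.2.1}$$
Only the case of $O_{2n}^\pm(q)$ with $f(\alpha_+)>0$ needs comment. There the four characters obtained by twisting $\rho_\pm$ with $\det$ restrict to two characters of $SO(V)$, both fixed by $\operatorname{sn}$. A similitude with nonsquare multiplier interchanges these two and carries $\operatorname{sn}$ to $\operatorname{sn}\cdot\det$. So exactly two of the four are fixed, as (4.2.1) requires.

If instead $f(\alpha_+)=0$, then $\tau(\chi)$ is the determinant of an isometry taking $(s,\rho)$ to $(-s,\rho)$. Such an isometry interchanges the two isotropic eigenspaces with $u=0$, and has determinant $1$ on their orthogonal complement. Hence $\tau(\chi)=(-1)^{|\pi_0|}$.

Fix one of the three series $Sp_{2n}$, $O_{2n+1}$, $O_{2n}$. Let $e_n^w$ be $E^w(G)$, summed over isometry classes as in 1.4.

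**Lemma 4.3.** *The series $\sum_n[q]^{-|\Phi^+|}e^w_nX^n$ is obtained by substituting $x_i=[q]^{1-i}X$ in the following series $\mathcal E^w$. Here $R=\prod_k(1-Y_k)$.*

| Case | Weight | $\mathcal E^w$ |
|---|---|---|
| $Sp_{2n}$, $q$ odd | $1$; $\omega$ | $c^{-1}S_B(c)S_D(c)R$; $\ c^{-1}S_B(c)S_D(0)R$ |
| $O_{2n+1}$, $q$ odd | $1$ | $S_B(c)^2R$ |
| $O_{2n}$, $q$ odd | $1$; $\omega$ | $S_D(c)^2R$; $\ S_D(c)S_D(0)R$ |
| $O_{2n+1}$ or $O_{2n}$, $q$ odd | $\varsigma$ | $\sum_\alpha(2[2])^{f(\alpha)}\mathbf x^{2\alpha}\prod_k(1+Y_k)$, with $\alpha$ of type $B$ or $D$ |
| $Sp_{2n}$; $O_{2n}$, $q$ even | $1$ | $c^{-1}S_B(c)$; $\ S_D(c)$ |
| $O_{2n}$ | thin | $\prod_j(1+\epsilon_wY_{2j-1})/(1-Y_{2j})$, for some $\epsilon_w\in\mathbb Z$ |

*Proof.* The $r$-dimensional cells of $\mathfrak a/W$ correspond to the Levi subgroups $GL_{n_1}\times\dots\times GL_{n_r}\times G(V^0)$. So the required series is the character series of the groups $G$ divided by that of the general linear groups.

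The unipotent parameters give $c^{-1}S_B(c)$ or $S_D(c)$. A factor of type $D$ weighted by $\iota$ or by its sign $\delta$ gives $S_D(0)$. Passing from $SO_{2n+1}$ to the two groups $O(V)$ multiplies by $c^2$.

A Frobenius orbit of length $e$, weighted by a sign $\varepsilon^{|\pi|}$, gives $\prod_k(1-\varepsilon^kY_k^e)^{-1}$. So the partition data contribute a product $\prod_kR_k(Y_k)$ to the quotient. We have $\log R_k(Y)=\sum_ra_rY^r/r$, where $a_r$ is the sum of the $k$-th powers of the signs over $u\in\mathbb F_{q^r}\setminus\{\pm2\}$, minus the corresponding sum over $\zeta\in\mathbb F_{q^r}^\times$.

- With no signs, or with $k$ even, $a_r=-1$ for odd $q$ and $a_r=0$ for even $q$. So $R_k$ is $1-Y$ or $1$, respectively.
- With $\omega$ and $k$ odd, the signs are $\eta(2+u)$ and $\eta(\zeta)$. So $a_r=-1$ and $R_k=1-Y$.
- With $\delta$ and $k$ odd, the sign of $u$ is $\pm\kappa^r$ according as its eigenvalues do or do not lie in $\mathbb F_{q^r}$. The sign in the second sum is $\kappa^r$. So $a_r=-\kappa^r-\kappa^r(q^r-1)$ and $R_k=1-\kappa qY$.

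This proves all entries not involving $\varsigma$ or $\tau$. In particular $\epsilon_\delta=\epsilon_{\delta\iota}=-\kappa q$. Also $\epsilon_\iota=\epsilon_{\omega\iota}=-1$ for odd $q$, and $\epsilon_\iota=0$ for even $q$.

For the remaining weights we use (4.2.1). The unipotent parameters give $\sum(2[2])^{f(\alpha)}\mathbf x^{2\alpha}$ if $w=\varsigma$. For $O_{2n+1}$ this includes the factor $2[2]$ from the one group with $\delta(V)=1$. If $w$ is thin, only $f=0$ survives, giving $\prod_j(1-Y_{2j}^2)^{-1}$.

Apart from $\pi_0$, the partitions are functions of $v=u^2\ne0,4$, and of $v=\zeta^2$ for general linear groups. Their $\omega$-signs are $\eta(4-v)$ and $\eta(-v)$. As above, they contribute $1-Y_k^2$. The partition $\pi_0$ contributes $(1-\epsilon^kY_k)^{-1}$. Here $\epsilon$ is the product of a factor $\eta(2)$ if $w$ involves $\omega$ and a factor $-1$ if $w$ involves $\tau$. Hence $R_k=1+\epsilon^kY$, which gives the remaining entries with $\epsilon_w=\epsilon$. ∎

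## 5. Proof of Theorem 1.5

### 5.1. Partitions and clusters

Put $\varepsilon=0,-1,1$ for the series $Sp_{2n}$, $O_{2n+1}$, $O_{2n}$, respectively. For a finitely supported sequence $\gamma$, put
$$h_i=\gamma_i-\gamma_{i+1}+1+(-1)^i\varepsilon .$$
If $\gamma=\alpha_++\alpha_-$, then $h_i$ is the sum of the two $i$-th gaps. Multiplying $\mathbf x^\gamma$ by $Y_k$ raises $h_k$ by $1$ and changes no other $h_i$.

Suppose that all $h_i\ge0$. Cut the positions between $i$ and $i+1$ whenever $h_i\ge2$, and call the pieces *clusters*. A cluster is a *run* if all its internal $h_i$ equal $1$. It is a *pair* if it has two positions and its internal $h_i$ is $0$.

Let $\mu$ be a partition as in 3.1, padded with zeros. Group its symplectic entries into consecutive pairs $(j,j)$, and replace each by $(j-1,j+1)$. Write the resulting sequence as $\tilde\mu_i=2\gamma_i+(-1)^i\varepsilon$. This defines $\gamma=\gamma(\mu)$, with $|\gamma|=n$ and
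$$\tilde\mu_i-\tilde\mu_{i+1}=2(h_i-1).$$
So $\mu\mapsto\gamma(\mu)$ is a bijection onto the sequences all of whose clusters are runs or pairs. The finite runs correspond to the nonzero quadratic parts $j$, and have lengths $m_j$. For $Sp_{2n}$ there is also a final infinite run.

The usual formula for centralizer dimensions [C, §13.1] becomes
$$\dim\mathfrak g_d(0)+\dim\mathfrak g_d(1)=\tfrac12\Big(\sum(2i-1)\mu_i\pm\#\{i:\mu_i\text{ odd}\}\Big)=\sum(2i-1)\gamma_i .$$
Hence $b(\mu)=n(\gamma(\mu))$.

Let $\bar o_m^w$ be the value asserted for $o_m^w$ in Theorem 1.5. If $q$ is even and $w=1$, put $a^w(\mu)=c^{2\operatorname{seg}(\mu)}$ for special $\mu$, and $a^w(\mu)=0$ otherwise. In all other cases, put
$$a^w(\mu)=\prod_j\bar o^w_{m_j},$$
the product being over the distinct nonzero quadratic parts of $\mu$.

**Lemma 5.2.** *In every case of Lemma 4.3, $\mathcal E^w=\sum_\mu a^w(\mu)\,\mathbf x^{\gamma(\mu)}$.*

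*Proof.* (a) *$q$ odd and $w=1,\omega$.* We find the coefficient of $\mathbf x^\gamma$ in $S(a)S(b)R$. It is a signed sum over decompositions $h_i=g_i+g_i'+t_i$, with $t_i\in\{0,1\}$ carrying the sign $(-1)^{t_i}$. Admissibility and the powers of $a,b$ depend only on the *state* of each $i$. This is one of $00$, $0{+}$, ${+}0$, ${+}{+}$, recording which of $g_i,g_i'$ are positive. The signed numbers of decompositions in each state are:

| | $00$ | $0{+}$ | ${+}0$ | ${+}{+}$ |
|---|---|---|---|---|
| $h_i=0$ | $1$ | $0$ | $0$ | $0$ |
| $h_i=1$ | $-1$ | $1$ | $1$ | $0$ |
| $h_i\ge2$ | $0$ | $0$ | $0$ | $1$ |

So the sum factorizes over clusters. By admissibility, both neighbours of a state $00$ are ${+}{+}$. Hence a cluster containing some $h_i=0$ contributes $1$ if it is a pair, and $0$ otherwise.

A run of length $1$ contributes $ab$. In a run of length $m\ge2$, the states may alternate between $0{+}$ and ${+}0$ in two ways. Each end position is then single in exactly one of the two sequences, and no other position is single. This gives $a^2+b^2$ for even $m$ and $2ab$ for odd $m$. The only other possibility is the state $00$ when $m=2$, which gives $-1$. So a run contributes $r_m(a,b)$.

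For $Sp_{2n}$, the states of the infinite run are forced. It contributes $a$ if it starts at an odd position, and $b$ otherwise. When $a=b=c$, this cancels the factor $c^{-1}$. When $(a,b)=(c,0)$, the same holds for an odd start. An even start forces an earlier run of odd length, and then both sides vanish.

(b) *$w=\varsigma$.* There is a unique decomposition $h_i=2g_i+t_i$ with $t_i\in\{0,1\}$, and $g_i>0$ exactly at the cuts. So clusters of length $1$, $2$ and $\ge3$ contribute $2[2]$, $1$ and $0$, as required.

(c) *$w$ thin.* Here $a^w(\mu)$ vanishes unless $\mu=(\mu'_1,\mu'_1,\mu'_2,\mu'_2,\dots)$, where $\mu'$ has distinct odd parts. In that case $\gamma_{2j-1}=\lceil\mu'_j/2\rceil$ and $\gamma_{2j}=\lfloor\mu'_j/2\rfloor$. These $\gamma$ are exactly the partitions with $\gamma_{2j-1}-\gamma_{2j}\in\{0,1\}$, and each difference $1$ carries a factor $\epsilon_w$. Their generating series is the product in Lemma 4.3.

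(d) *$q$ even and $w=1$.* Take $\gamma=\alpha$. Then $h_i=g_i$ for odd $i$, and $h_i=g_i+1$ for even $i$. So $\alpha$ is admissible exactly when all clusters are runs or pairs and every pair starts at an odd position. This says that $\alpha=\gamma(\mu)$ with $\mu$ special.

The single positions are the odd positions which begin a run and the even positions which end a run. These two kinds alternate, and those of the second kind are the ends of the segments. Hence $f(\alpha)=2\operatorname{seg}(\mu)$ for $O_{2n}$, and $f(\alpha)=2\operatorname{seg}(\mu)+1$ for $Sp_{2n}$. ∎

### 5.3. The induction

We prove all parts of Theorem 1.5 together, by induction on $m=\dim V$.

First let $m$ be odd and $w\ne1,\varsigma$. Since $\det(-1)=-1$, tensoring with $\det$ reverses $\omega$, preserves $\varsigma$, and fixes no character of any $P_x$. Also, rescaling the form reverses $\delta$. Hence $o_m^w=0$, as asserted.

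All other cases are covered by Lemma 4.3. By Lemma 5.2 and the equality $b(\mu)=n(\gamma(\mu))$,
$$e_n^w=\sum_\mu[q]^{|\Phi^+|-b(\mu)}\,a^w(\mu).\tag{5.3.1}$$
Theorem 2.1, summed over the isometry classes of $V$, gives a second expression for $e_n^w$ as a sum over $\mu$. We claim that the two expressions have the same term for every $\mu\ne(1^m)$. The induction hypothesis applies to all classical factors of $C_\lambda$, since they act on spaces of dimension less than $m$.

If $q$ is odd, the claim follows from Proposition 3.4(1) and the description of $C_\lambda$ in 3.1 and 3.2.

If $q$ is even and $\mu$ is not special, the term vanishes by Proposition 3.4(2) and parts (1) and (3) of the induction hypothesis. Also $a^w(\mu)=0$; for thin $w$ this holds because some quadratic part has odd multiplicity.

If $q$ is even and $\mu$ is special, we use Proposition 3.4(1). Each symplectic factor contributes $1$. A segment with one member, of dimension $m'$, contributes $\bar o_{m'}^w$. A longer segment has two rational forms, each with a factor $\mathbb Z/2$ on which $\det$ is nontrivial. It therefore contributes $4[2]=c^2$ if $w=1$, and $0$ if $w$ is thin. The product of these contributions is $a^w(\mu)$.

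The claim follows, so the terms for $\mu=(1^m)$ also agree. In Theorem 2.1 this term is $A^w(Sp(V))$ or $o_m^w$. In (5.3.1) it is $1$ or $\bar o_m^w$, respectively. This proves Theorem 1.5, and with it Theorem 0.5. ∎

## 6. Final remarks

For even $q$, Lemma 4.3 says that $E^1(G)$ is the sum of $[\operatorname{cod}\rho]$ over the unipotent characters $\rho$ of $G$. The proof shows how Theorem 2.1 divides up this sum. A diagram satisfying Geck's nondegeneracy condition contributes the count for one Lusztig family, and every other diagram contributes zero. So the characterization of special classes in [G] and [DY] is reflected in the $2$-local structure of $G$.

Three cases are not treated here: the blocks of spin groups in odd characteristic which do not come from $\Omega(V)$, the exceptional groups, and the forms of Dade's conjecture which keep track of outer automorphisms. Theorem 2.1 holds for the spin and exceptional groups in every characteristic. To apply it, one must evaluate the terms $A(d,\lambda)$ for their disconnected stabilizers and compare the result with Lusztig's classification.
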